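\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem*{mainthm}{Theorem \ref{MainThm}}
\newtheorem*{maincor}{Corollary \ref{MainCor}}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Nonexpansive Retracts of Teichm\"uller Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a proper subset of the Teichm\"uller space $\cT_{g,n}$ that is the image of a $1$-Lipschitz retraction for the Teichm\"uller metric has real dimension at most six. The bound is independent of $g$ and $n$, it is attained, and the retraction is not assumed to be holomorphic or even differentiable. It follows that a $1$-Lipschitz self-map of $\cT_{g,n}$ fixing eight points in general position is an isometry.
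\end{abstract}

\section{Introduction}

A subset of a metric space is a \emph{nonexpansive retract} if there is a $1$-Lipschitz retraction onto it. Every nonempty closed convex subset of a Hadamard manifold has this property. So does every nonempty fixed set of a $1$-Lipschitz self-map of a finite dimensional normed space \cite{Bruck}. For the Teichm\"uller space $\cT_{g,n}$ with the Teichm\"uller metric, work on retractions has concentrated on holomorphic ones, which are $1$-Lipschitz by Royden's theorem \cite{Royden}. Kra \cite{Kra} constructed holomorphic retractions onto the Teichm\"uller discs of Abelian differentials, and Markovi\'c \cite{MarkovicCar} found discs that admit none. The converse of Kra's theorem was studied in \cite{GekhtmanMarkovic} and \cite{AANZ}. A holomorphic section of a forgetful map also yields a retraction, and these sections were classified by Hubbard \cite{Hubbard} and by Earle and Kra \cite{EarleKra}. We consider arbitrary $1$-Lipschitz retractions onto arbitrary subsets. Throughout, the dimension of a subset is its topological dimension.

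\begin{mainthm}
If $\cC \neq \cT_{g,n}$ is a nonexpansive retract of $\cT_{g,n}$, then $\dim \cC \leq 6$.
\end{mainthm}

The number six cannot be lowered. Forgetting the marked point of a surface in $\cT_{2,1}$ and marking a Weierstrass point instead gives a holomorphic retraction onto a copy of $\cT_{2,0}$. We do not classify the retracts of dimension at most six.

A nonexpansive retract contains the geodesic between any two of its points, so the natural candidates are the totally geodesic submanifolds. For their classification see \cite{BenirschkeServan} and \cite{Contractive}. To our knowledge, it was not known whether even the hyperelliptic locus is a nonexpansive retract. There is no obstruction to first order, since averaging over the involution projects the tangent space onto that of the locus with norm one. Theorem \ref{MainThm} rules out a $1$-Lipschitz retraction onto the fixed set of a hyperelliptic involution for $g \geq 3$, and onto the fixed set of an orientation reversing involution for $g \geq 4$. It also shows that an isometric embedding of a Teichm\"uller space of complex dimension at least four into a larger one never has a $1$-Lipschitz left inverse.

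Retractions arise as limits of iterates, so the theorem restricts all $1$-Lipschitz self-maps. Say that $X_0, \ldots, X_7$ are in \emph{general position} if the geodesics from $X_0$ to the other seven points have $\bR$-linearly independent initial vectors.

\begin{maincor}
Let $f: \cT_{g,n} \to \cT_{g,n}$ be a $1$-Lipschitz map with a bounded orbit. Either $f$ is a surjective isometry, or the accumulation points of all orbits of $f$ lie in one nonexpansive retract of dimension at most six. In particular, if $f$ fixes eight points in general position, then it is a surjective isometry.
\end{maincor}

The proof uses only classical Teichm\"uller theory, chiefly the inequalities of Reich and Strebel \cite{ReichStrebel}. It draws on several known ideas. The linearization in Section \ref{ConeSect} is standard in Banach space theory, cf. \cite{Lindenstrauss, DavisEnflo}. The use of the singularities of the $L^1$ norm in Section \ref{SymSect} goes back to Royden, and it was applied to projections of norm one in \cite{Hubbard, EarleKra}. The second order inequality in Section \ref{BetaSect} is a relative of the stability inequality for minimal surfaces in products of $\bR$-trees, whose failure was discovered by Markovi\'c \cite{MarkovicMin} and studied further by Markovi\'c, Sagman, and Smillie \cite{MSS}. Our obstruction comes from comparing a moving triple zero with the double zero of its derivative.

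\section{Preliminaries}

We refer to \cite{Gardiner} for the Teichm\"uller theory recalled here.

\medskip

\noindent \textbf{Teichm\"uller Space:} Write $\cT = \cT_{g,n}$, and let $d = \frac{1}{2}\log K$ be the Teichm\"uller distance, where $K$ is the least dilatation. For $X \in \cT$, let $\Sigma \subset X$ be the set of marked points, and let $Q(X)$ be the space of quadratic differentials that are holomorphic except for at most simple poles on $\Sigma$, with norm $\|q\| = \int_X |q|$. A Beltrami differential $\mu$ with $\|\mu\|_\infty < 1$ determines a point $X^\mu \in \cT$. The tangent space $T_X$ is dual to $Q(X)$ under $\langle \mu, q \rangle = \int_X \mu q$. The dual norm is continuous on the tangent bundle, and $d$ is its path metric. The space $\cT$ is proper and uniquely geodesic.

\medskip

\noindent \textbf{Duality:} For $q \neq 0$, let $v_q \in T_X$ be the class of $\bar q/|q|$. It is the only unit vector $v$ with $\re\langle v, q\rangle = \|q\|$. Every unit vector equals $v_q$ for some $q$, which is unique up to a positive factor. Thus the norm on $T_X$ is strictly convex, and it is differentiable at $v_q$ with derivative $\re\langle \cdot, q\rangle/\|q\|$. Annihilators of real subspaces are taken with respect to $\re\langle \cdot,\cdot\rangle$.

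\medskip

\noindent \textbf{Exponential Map:} For $t \geq 0$, put $\exp_X(tv_q) = X^{\tanh(t)\bar q/|q|}$. By Teichm\"uller's theorem, $\exp_X: T_X \to \cT$ is a homeomorphism sending rays isometrically to geodesic rays. In a holomorphic chart tangent to the identity, $\exp_X(v) = v + O(\|v\|^2)$. Hence, uniformly on bounded sets,
\begin{equation}\label{Blowup}
\lim_{\lambda \to 0^+} \lambda^{-1} d(\exp_X(\lambda v), \exp_X(\lambda w)) = \|v - w\|.
\end{equation}

\medskip

\noindent \textbf{The Reich-Strebel Inequalities:} Let $Y \in \cT$, let $\nu$ be a Beltrami differential on $Y$ with $\|\nu\|_\infty<1$, and let $\phi \in Q(Y)$ have norm one. Set
$$I(\nu, \phi) = \int_Y \frac{|1 + \nu\phi/|\phi||^2}{1 - |\nu|^2}\,|\phi|.$$
If $F$ has Beltrami coefficient $\nu$, the fraction equals $|DF(u)|^2/\det DF$, where $u$ is a unit vector that is horizontal for $\phi$. By \cite{ReichStrebel}, see also \cite[Ch. 6]{Gardiner},
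\begin{equation}\label{RS1}
e^{-2d(Y, Y^\nu)} \leq I(\nu, \phi) \quad \text{for every } \phi,
\end{equation}
\begin{equation}\label{RS2}
e^{2d(Y, Y^\nu)} \leq I(\nu, \phi) \quad \text{if } Y^\nu = \exp_Y(tv_\phi) \text{ for some } t > 0.
\end{equation}

\medskip

\noindent \textbf{Retracts:} From now on, $R: \cT \to \cT$ is a $1$-Lipschitz map with $R \circ R = R$, and $\cC = R(\cT)$. In a uniquely geodesic space, a $1$-Lipschitz map fixing two points fixes the segment between them. Hence $\cC$ is closed and convex. The same holds for nonexpansive retracts of $T_X$.

\subsection{The Tangent Cone}
\label{ConeSect}

\begin{lemma}\label{Linear}
Let $r: T_X \to T_X$ be a $1$-Lipschitz map fixing a real subspace $E$ pointwise, and let
$$E' = \{\xi \in T_X : \re\langle \xi, q\rangle = 0 \text{ whenever } v_q \in E\}.$$
Then $E \cap E' = 0$, and $r(v) - v \in E'$ for all $v$. If $T_X = E + E'$, then the annihilator $V \subset Q(X)$ of $E'$ has the same dimension as $E$, and $v_q \in E$ for every nonzero $q \in V$.
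\end{lemma}

\begin{proof}
Let $v_q \in E$. Letting $t \to \pm\infty$ in $\|tv_q - r(v)\| \leq \|tv_q - v\|$ gives $\re\langle r(v), q\rangle = \re\langle v, q\rangle$. For $\xi \in E'$ and $t \geq 0$, pairing with $q$ gives $\|tv_q + \xi\| \geq t$. Thus $E \cap E' = 0$, and if $T_X = E + E'$, the projection $\Pi$ onto $E$ along $E'$ does not increase norms. For nonzero $q \in V$ we have $\re\langle \Pi v_q, q\rangle = \|q\|$, so $\Pi v_q = v_q$.
\end{proof}

For $X \in \cC$, let $K_X \subset T_X$ be the closure of the cone over $\exp_X^{-1}(\cC)$, and let $E_X$ be its real span. Call $X$ \emph{regular} if $K_X = E_X$. Put
$$R_\lambda(v) = \lambda^{-1}\exp_X^{-1}\big(R(\exp_X(\lambda v))\big).$$

\begin{lemma}\label{Cone}
Let $X \in \cC$.
\begin{itemize}
\item[(1)] Every sequence $\lambda \to 0^+$ has a subsequence along which $R_\lambda$ converges locally uniformly to a $1$-Lipschitz retraction of $T_X$ onto $K_X$.
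\item[(2)] We have $\dim E_X = \dim \cC$. If $X$ is regular, then $\exp_X^{-1}(\cC)$ is a neighborhood of $0$ in $E_X$.
\item[(3)] Some open subset $O$ of $\cC$ is homeomorphic to a ball and consists of regular points.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|R_\lambda(v)\| \leq \|v\|$, and \eqref{Blowup} gives $\|R_\lambda(v) - R_\lambda(w)\| \leq \|v - w\| + o(1)$ on bounded sets. The Arzel\`a-Ascoli argument provides a $1$-Lipschitz subsequential limit. The map $R_\lambda$ is a retraction onto $\lambda^{-1}\exp_X^{-1}(\cC)$. Since $\cC$ is convex, these sets increase as $\lambda$ decreases, and their union is dense in $K_X$. This proves (1).

In particular, $K_X$ is convex, so it contains a closed ball of $E_X$. On this ball, $R_\lambda$ takes values in $E_X$ and is uniformly close to the identity for small $\lambda$. By Brouwer's theorem, its image contains a smaller concentric ball. Hence $\exp_X^{-1}(\cC)$ is a subset of $E_X$ with nonempty interior. If $X$ is regular, the ball can be centered at $0$. This proves (2).

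Let $O$ be the image under $\exp_X$ of an open ball of $E_X$ contained in $\exp_X^{-1}(\cC)$. For $X' \in O$, the map $\exp_{X'}^{-1}$ embeds $O$ in $E_{X'}$, which has the same dimension by (2). By invariance of domain, the image is a neighborhood of $0$, so $X'$ is regular.
\end{proof}

\begin{corollary}\label{FirstOrder}
Let $X \in \cC$ be regular. There is a real subspace $V_X \subset Q(X)$ of dimension $\dim \cC$ with the following properties.
\begin{itemize}
\item[(1)] If $q \in V_X$ is nonzero, then $\exp_X(tv_q) \in \cC$ for small $t > 0$.
\item[(2)] If $Z(s)$ is a path with $Z(0) = X$ whose derivative at $s = 0$ annihilates $V_X$, then $d(X, R(Z(s))) = o(s)$ as $s \to 0^+$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Lemma \ref{Linear} to $E = E_X$ and to any limit $r$ of the maps $R_\lambda$. It shows that $T_X = E \oplus E'$ and that $r$ is the projection along $E'$. Let $V_X$ be the annihilator of $E'$. Then (1) follows from Lemmas \ref{Linear} and \ref{Cone}(2). If $\xi = Z'(0) \in E'$, then $R_s(\xi) \to 0$ and $d(Z(s), \exp_X(s\xi)) = o(s)$, which gives (2).
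\end{proof}

\section{Local Symmetries}
\label{SymSect}

In this section, $V \subset Q(X)$ is any real subspace of dimension $m \geq 7$. If $j$ is an anticonformal map, $j^*q$ denotes the complex conjugate of the pullback of $q$, so that it is again meromorphic.

\begin{definition}
A \emph{local symmetry} of $V$ is a conformal or anticonformal embedding $j$ of an open disc $\Delta \subset X$ into $X \setminus \Delta$ such that $j^*q = \rho q$ for all $q \in V$, where $\rho$ is a meromorphic function independent of $q$. We call $\rho$ the \emph{multiplier} of $j$.
\end{definition}

Let $m_p$ be the least order at $p$ of an element of $V$, and let $S$ be the finite set $\Sigma \cup \{p : m_p \neq 0\}$. We regard the elements of $V$ as holomorphic sections, with no common zero, of the line bundle $\cL = \omega_X^{\otimes 2}(-\sum m_p\, p)$. Zeros are understood in this sense for the rest of the section. In a local coordinate and trivialization, evaluation at $p$ is a nonzero vector $\gamma(p)$ in the complex $m$-dimensional space $H = \mathrm{Hom}_{\bR}(V, \bC)$, and it depends holomorphically on $p$.

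\begin{lemma}\label{Jets}
There is a dense open set $\Omega \subset X \setminus S$ at each point of which
$$\gamma,\ \gamma',\ \gamma'',\ \gamma''',\ \overline{\gamma},\ \overline{\gamma'},\ \overline{\gamma''}$$
are linearly independent over $\bC$. Consequently, for $p \in \Omega$, the map $V \to \bC^3$ taking $2$-jets at $p$ is onto, and some $q \in V$ has a zero of order exactly three at $p$.
\end{lemma}

\begin{proof}
Work in any coordinate disc. If a holomorphic curve spans a space of dimension $N$, then its first $N$ derivatives, counting the curve itself, are independent off a discrete set, since its Wronskian is not identically zero.

Let $\Gamma \subset H$ be the span of $\gamma$, and let $k = \dim \Gamma$. The subspace $\Gamma + \overline{\Gamma}$ is invariant under conjugation and annihilates no nonzero element of $V$, so it equals $H$. Hence $k \geq 4$. Apply the Wronskian remark to $\gamma$ and to its image in $H/\overline{\Gamma}$. For general $p$, the span $\Gamma_p$ of $\gamma(p), \ldots, \gamma'''(p)$ has dimension four, and
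$$\dim(\Gamma_p + \overline{\Gamma}) = \min(k + 4, m) \geq 7.$$
The curve $\overline{\gamma}$ therefore spans at least three dimensions modulo $\Gamma_p$. For general $p'$, the vectors $\overline{\gamma(p')}, \overline{\gamma'(p')}, \overline{\gamma''(p')}$ are independent modulo $\Gamma_p$. Thus some $7 \times 7$ minor is a nonzero holomorphic function of $(p, \overline{p'})$. Such a function cannot vanish on an open subset of the diagonal $p' = p$.
\end{proof}

\begin{lemma}\label{LogTerm}
Suppose $\psi \in Q(X)$ satisfies $\re\langle v_q, \psi\rangle = 0$ for all nonzero $q \in V$. If some $q \in V$ has a double zero at $p \in \Omega$, and its other zeros are simple and lie outside $S$, then $\psi(p) = 0$.
\end{lemma}

\begin{proof}
Let $\phi \in V$ and $u = \phi/q$. Put $\sigma(z) = \overline{(1+z)}/|1+z| - 1$, so that $|\sigma(z)| \leq 2\min(1, |z|)$ and $\sigma(z) = (\bar z - z)/2 + O(|z|^2)$. For small $\varepsilon > 0$,
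$$\langle v_{q + \varepsilon\phi} - v_q, \psi\rangle = \int_X \psi\,\frac{\bar q}{|q|}\,\sigma(\varepsilon u).$$
Write $q = (bx^2 + \cdots)\,dx^2$ on a small disc $|x| < \delta$ about $p$. Outside this disc $|\psi u|$ is integrable, so that region contributes $O(\varepsilon)$. So does the disc $|x| < \sqrt{\varepsilon}$, and so does the error $O(\varepsilon^2|x|^{-4})$ on the remaining annulus. We are left with
$$\frac{\varepsilon}{2}\int_{\sqrt{\varepsilon} < |x| < \delta}\left(\frac{\psi\bar\phi}{|q|} - \frac{\psi\phi\,\bar q}{q\,|q|}\right) = \frac{\pi}{2}\,\frac{\psi(p)\overline{\phi(p)}}{|b|}\,\varepsilon\log\frac{1}{\varepsilon} + O(\varepsilon),$$
because the leading term of the second summand has mean zero on circles. Hence $\re(\psi(p)\overline{\phi(p)}) = 0$. By Lemma \ref{Jets}, $\phi(p)$ can be any complex number.
\end{proof}

\begin{proposition}\label{SymExists}
If the vectors $v_q$, for nonzero $q \in V$, lie in a proper real subspace of $T_X$, then $V$ has a local symmetry.
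\end{proposition}

\begin{proof}
Choose $\psi \neq 0$ annihilating that subspace. By Lemma \ref{Jets}, the pairs $(p, q) \in \Omega \times V$ such that $q$ has a zero of order exactly two at $p$ form a real analytic manifold $M$, and $M \to \Omega$ is a surjective submersion. Restrict to a small neighborhood of a point of $M$ where the cardinality of $S \cup \{q = 0\}$ is maximal. There no zero of $q$ splits or leaves $S$. So the zeros have constant multiplicities and vary real analytically, and those in $S$ do not move.

Since $\psi$ does not vanish on an open set, Lemma \ref{LogTerm} shows that $q$ has a zero $\tilde p \neq p$ that is multiple or lies in $S$. In both cases, differentiating $q(\tilde p) = 0$ along a tangent vector $(\dot p, \dot q)$ of $M$ gives $\dot q(\tilde p) = 0$. The tangent vectors of $M$ are the solutions of
$$\dot q(p) = 0, \qquad \dot q'(p) + q''(p)\dot p = 0,$$
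so $\dot q$ can be any element of $V$ vanishing at $p$. Therefore
$$\gamma(\tilde p) = a\,\gamma(p) + b\,\overline{\gamma(p)}, \qquad (a, b) \neq (0,0).$$
Choose a real analytic local section of $M \to \Omega$, so that $\tilde p$, $a$, and $b$ become real analytic functions of $p$. Modulo $\gamma(p)$ and $\overline{\gamma(p)}$, differentiation yields
$$(\partial \tilde p)\,\gamma'(\tilde p) \equiv a\,\gamma'(p), \qquad (\bar\partial \tilde p)\,\gamma'(\tilde p) \equiv b\,\overline{\gamma'(p)}.$$
By Lemma \ref{Jets}, $ab = 0$. On a disc where $a \neq 0$, we get $b = 0$, $\partial\tilde p \neq 0$, and $\bar\partial\tilde p = 0$. After shrinking the disc, $p \mapsto \tilde p$ is then a conformal local symmetry. If instead $b \neq 0$, we obtain an anticonformal one in the same way.
\end{proof}

\begin{lemma}\label{Extend}
If every local symmetry of $V$ has multiplier $-1$, then every local symmetry extends to a conformal or anticonformal automorphism of $X$.
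\end{lemma}

\begin{proof}
Let $\overline{X}$ be the conjugate surface. The maps $[\gamma]: X \to \mathbb{P}(H)$ and $[\overline{\gamma}]: \overline{X} \to \mathbb{P}(H)$ are holomorphic and nonconstant. Together they define a branched covering from $X \sqcup \overline{X}$ to the normalization of their image. If the latter has two components, conjugation exchanges them, so the covering has a well defined degree. Up to shrinking domains, the local symmetries are exactly the local deck transformations, other than the identity, that are defined on discs in $X$.

If the degree were at least three, there would be distinct local symmetries $j_1, j_2$ on one disc. A restriction of $j_2 \circ j_1^{-1}$ would then be a local symmetry with multiplier $1$. Hence the degree is at most two, and any local symmetry is a restriction of the deck involution.
\end{proof}

\section{The Functional $\beta$}
\label{BetaSect}

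Although $R$ need not have a second derivative, the distances to points of $\cC$ provide a substitute for one. An \emph{admissible family} on $X$ is a family of Beltrami differentials with an expansion
$$\mu_s = s\mu' + s^2\mu'' + o(s^2) \quad \text{in } L^\infty, \qquad s \to 0^+.$$
We write $\|\mu'\|_q^2 = \int_X |\mu'|^2|q|$.

\subsection{The Distance to Second Order}

\begin{lemma}\label{Distance}
Let $\|q\| = 1$, $L > 0$, and $Y = \exp_X(Lv_q)$.
\begin{itemize}
\item[(1)] As $\|\mu\|_\infty \to 0$, we have $d(X^\mu, Y) \geq L - \re\langle\mu, q\rangle - O(\|\mu\|_\infty^2)$.
\item[(2)] There is a constant $C$, depending only on $q$ and $L$, such that every admissible family satisfies
$$d(X^{\mu_s}, Y) \leq L - \re\langle\mu_s, q\rangle + Cs^2\|\mu'\|_q^2 + o(s^2).$$
\end{itemize}
\end{lemma}

\begin{proof}
Use natural coordinates $z$ for $q$, in which Beltrami differentials become functions. The Teichm\"uller map $A: X \to Y$ is $w = e^L\re z + ie^{-L}\im z$. It preserves area, and we use it to identify functions on $X$ and $Y$. Let $F: Y \to X^\mu$ be $A^{-1}$ followed by the map with coefficient $\mu$. If $u$ is a unit vector on $Y$ and $b = A^{-1}u$, then
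\begin{equation}\label{Stretch}
\frac{|DF(u)|^2}{\det DF} = \frac{|b + \mu\bar b|^2}{1 - |\mu|^2}.
\end{equation}
For $\phi = dw^2$ we have $b = e^{-L}$, and \eqref{RS1} gives
$$e^{-2d(X^\mu, Y)} \leq e^{-2L}\big(1 + 2\re\langle\mu, q\rangle + O(\|\mu\|_\infty^2)\big).$$
This proves (1).

For (2), let $\phi_s \in Q(Y)$ be the unit differential of the geodesic from $Y$ to $X^{\mu_s}$. Then $\phi_s \to \phi_0 = -dw^2$. Let $\theta$ be the angle between the horizontal directions of $\phi_s$ and $\phi_0$. When $u$ is horizontal for $\phi_s$, we have $b = e^L(i\cos\theta \pm e^{-2L}\sin\theta)$. Put $2\kappa = 1 - e^{-4L}$. Then $e^{-2L}$ times \eqref{Stretch} equals
$$1 - 2\kappa\sin^2\theta - 2\re\mu_s + O(|\mu_s||\sin\theta| + |\mu_s|^2),$$
which is at most $1 - \kappa\sin^2\theta - 2\re\mu_s + C_1|\mu_s|^2$, where $C_1$ depends only on $L$. By \eqref{RS2},
$$e^{2(d(X^{\mu_s}, Y) - L)} \leq 1 - 2\re\langle\mu_s, q\rangle + C_1s^2\|\mu'\|_q^2 + D_s + o(s^2),$$
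where
$$D_s = -2\int_Y (|\phi_s| - |\phi_0|)\re\mu_s - \kappa\int_Y |\phi_s|\sin^2\theta.$$
It remains to bound $\limsup D_s/s^2$ by a fixed multiple of $\|\mu'\|_q^2$.

Take a sequence realizing the upper limit. We may assume that $\phi_s = \phi_0 + \varepsilon_s\psi_s$ with $\varepsilon_s > 0$, $\|\psi_s\| = 1$, and $\psi_s \to \psi$. Put $f = \psi/\phi_0$. Since $\|\phi_s\| = \|\phi_0\|$, dominated convergence gives $\int (\re f)|\phi_0| = 0$. In particular, $f$ is not a real constant, so
$$N(\psi) = \int_Y (\im f)^2|\phi_0| \in (0, \infty].$$
The first integral in $D_s$ equals $s\varepsilon_s(J + o(1))$, where $J = \int (\re f)(\re\mu')|\phi_0|$. The argument of $\phi_s/\phi_0$ is $\pm 2\theta$, so Fatou's lemma gives
$$\liminf \varepsilon_s^{-2}\int_Y |\phi_s|\sin^2\theta \geq N(\psi)/4.$$
Maximizing over $\varepsilon_s$, we find
$$\limsup D_s/s^2 \leq \frac{4J^2}{\kappa N(\psi)},$$
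where the right side is zero if $N(\psi) = \infty$.

If $N(\psi) < \infty$, then $\int |f|^2|\phi_0|$ is finite too, because $|f|^2$ and $(\im f)^2$ have comparable means on small circles about each pole of $f$. The differentials $\psi$ with $N(\psi) < \infty$ and $\int (\re f)|\phi_0| = 0$ form a finite dimensional real vector space, on which $N$ is a positive definite quadratic form. Hence $\int |f|^2|\phi_0| \leq C_2N(\psi)$, where $C_2$ depends only on $\phi_0$. By the Cauchy-Schwarz inequality, $J^2 \leq C_2N(\psi)\|\mu'\|_q^2$.
\end{proof}

\subsection{Existence of $\beta$}

\begin{proposition}\label{Beta}
Let $X \in \cC$ be regular. There are finite constants $C(q)$, for $q \in V_X$, with the following property. Let $Z(s)$ be a path defined by an admissible family, such that $Z'(0)$ annihilates $V_X$. Then there is a linear functional $\beta: V_X \to \bR$ such that
$$|\beta(q) - \re\langle\mu'', q\rangle| \leq C(q)\,\|\mu'\|_q^2$$
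for every $q \in V_X$ and every admissible family $\mu_s$ with $X^{\mu_s} = Z(s)$ for small $s$.
\end{proposition}

\begin{proof}
By Corollary \ref{FirstOrder}(2), $R(Z(s)) = X^{\nu_s}$ with $\|\nu_s\|_\infty = o(s)$. Put $\beta_s(q) = s^{-2}\re\langle\nu_s, q\rangle$. For each unit $q \in V_X$, fix $L > 0$ such that $Y = \exp_X(Lv_q)$ lies in $\cC$. Since $R$ fixes $Y$,
$$d(X^{\nu_s}, Y) \leq d(X^{\mu_s}, Y).$$
Apply Lemma \ref{Distance}(1) to the left side and Lemma \ref{Distance}(2) to the right side. As $\re\langle\mu', q\rangle = 0$, we obtain
$$\liminf_{s \to 0^+}\beta_s(q) \geq \re\langle\mu'', q\rangle - C\|\mu'\|_q^2.$$
The same argument for $-q$ gives the corresponding upper bound. Let $C(q)$ be the larger of the two constants, and extend it by $C(tq) = C(q)$ for $t > 0$ and $C(0) = 0$. The functionals $\beta_s$ stay bounded on a basis of $V_X$, and any subsequential limit $\beta$ has the required property.
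\end{proof}

Note that $\beta$ is attached to the path $Z(s)$, whereas the family representing the path may be adapted to $q$.

\section{Proof of the Main Theorem}

The remaining ingredient is the following restriction on multipliers. We first deduce the results of the introduction from it, and then prove it in Section \ref{PropSect}.

\begin{proposition}\label{MinusOne}
Let $\dim \cC \geq 7$, and let $X \in \cC$ be regular. Then every local symmetry of $V_X$ has multiplier $-1$.
\end{proposition}

\begin{theorem}\label{MainThm}
If $\cC \neq \cT_{g,n}$ is a nonexpansive retract of $\cT_{g,n}$, then $\dim \cC \leq 6$.
\end{theorem}

\begin{proof}
Let $\cC$ be a nonexpansive retract with $\dim \cC \geq 7$. We show that $\cC = \cT$.

First suppose that $\dim \cC < \dim \cT$, and let $O$ be as in Lemma \ref{Cone}(3). For $P \subset \Sigma$ with $2g - 2 + |P| > 0$, let $\pi_P: \cT \to \cT_{g,|P|}$ forget the marked points outside $P$. For each extended mapping class $\iota$ acting on $\cT_{g,|P|}$, consider the closed subset of $O$ on which $\iota\pi_P = \pi_P$. There are countably many such sets. By Baire's theorem, some $X \in O$ lies on the frontier of none of them. Thus any $\iota$ fixing $\pi_P(X)$ also fixes $\pi_P(X')$ for all $X' \in \cC$ near $X$.

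Since $E_X \neq T_X$, Proposition \ref{SymExists} gives a local symmetry of $V_X$. By Proposition \ref{MinusOne} and Lemma \ref{Extend}, it extends to a conformal or anticonformal automorphism $\iota$ of $X$ with $\iota^*q = -q$ for all $q \in V_X$. This automorphism preserves the set $P$ of points at which some element of $V_X$ has a pole, and $2g - 2 + |P| > 0$ because $\dim V_X \geq 7$. So $\iota$ defines an extended mapping class fixing $\pi_P(X)$. Let $q \in V_X$ be nonzero. For small $t > 0$, the point $\exp_X(tv_q)$ lies in $\cC$, and $\pi_P$ maps it to the ray from $\pi_P(X)$ determined by the same differential $q$. Since $\iota$ fixes the image point, uniqueness of Teichm\"uller maps gives $\iota^*q = q$. This is a contradiction. Hence $\dim \cC = \dim \cT$, and this even number is at least eight.

Now let $X$ be any point of $\cC$, and suppose that $K_X \neq T_X$. By Lemma \ref{Cone}, $K_X$ is a convex set with nonempty interior, and there is a $1$-Lipschitz retraction onto it. Rescale this retraction about a boundary point at which $K_X$ has a unique supporting hyperplane. A subsequential limit is a $1$-Lipschitz retraction $r$ onto a closed half-space, bounded by a hyperplane $E$ through $0$. For $v$ outside the half-space, $r(v) - v \notin E$. Lemma \ref{Linear} therefore provides a real hyperplane $V \subset Q(X)$ with $v_q \in E$ for all nonzero $q \in V$. By Proposition \ref{SymExists}, $V$ has a local symmetry $j$, with multiplier $\rho$. For general $p$, the real linear map
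$$Q(X) \to \bC, \qquad q \mapsto (j^*q)(p) - \rho(p)q(p),$$
vanishes on $V$, so it is not onto. On the other hand, $3g - 3 + n \geq 4$ implies $4g - 4 + n \geq 2g + 1$. By Riemann-Roch, the values of $q \in Q(X)$ at the distinct points $p$ and $j(p)$ can be prescribed freely, so the map is onto. This contradiction shows that $K_X = T_X$ for every $X \in \cC$. By Lemma \ref{Cone}(2), $\cC$ is open. It is also closed, so $\cC = \cT$.
\end{proof}

\begin{corollary}\label{MainCor}
Let $f: \cT_{g,n} \to \cT_{g,n}$ be a $1$-Lipschitz map with a bounded orbit. Either $f$ is a surjective isometry, or the accumulation points of all orbits of $f$ lie in one nonexpansive retract of dimension at most six. In particular, if $f$ fixes eight points in general position, then it is a surjective isometry.
\end{corollary}

\begin{proof}
By the Arzel\`a-Ascoli theorem, the subsequential limits of the iterates of $f$ form a nonempty compact semigroup. Such a semigroup contains an idempotent $R = \lim f^{k_i}$, where $k_i \to \infty$. This is a $1$-Lipschitz retraction commuting with $f$, so $\cC = R(\cT)$ is invariant under $f$. For each $X$, the sequence $d(f^k(X), f^k(R(X)))$ is nonincreasing and tends to zero along $k_i$. Hence $\cC$ contains every accumulation point of every orbit.

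If $\dim \cC \geq 7$, then $R$ is the identity by Theorem \ref{MainThm}. From
$$d(X, Y) \geq d(f(X), f(Y)) \geq \lim d(f^{k_i}(X), f^{k_i}(Y)) = d(X, Y)$$
we see that $f$ is isometric. Its image is closed and dense, so it is onto. Finally, if $f$ fixes points $X_0, \ldots, X_7$ in general position, then they lie in $\cC$, and $\dim \cC = \dim E_{X_0} \geq 7$.
\end{proof}

\subsection{Proof of Proposition \ref{MinusOne}}
\label{PropSect}

Write $V = V_X$, and let $j$ be a local symmetry with multiplier $\rho$. Let $\Delta = \{|x| \leq 1\}$ be a closed coordinate disc in the domain of $j$ such that $\Delta \cup j(\Delta)$ avoids $\Sigma$ and $\rho$ is holomorphic on $\Delta$. On $\Delta$ we write $q = q(x)\,dx^2$. We also fix a number $c \in \bC$. The disc and the number will be specified at the end.

\subsubsection{A Paired Schiffer Variation}

A \emph{test function} is a smooth function $\tau: \Delta \to \bC$ that equals $1/x$ near $\partial\Delta$. Put
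$$c_1 = -c\rho(0), \qquad c_2 = c, \qquad h(x) = c_1^2 + c_2^2\rho(x).$$

\begin{lemma}\label{Schiffer}
There are a linear functional $\beta: V \to \bR$ and a constant $B$ such that, for all $q \in V$ and all test functions $\tau$,
$$\left|\beta(q) + \re\int_\Delta hq\,\tau_x\tau_{\bar x}\right| \leq B\,C(q)\int_\Delta |q|\,|\tau_{\bar x}|^2.$$
\end{lemma}

\begin{proof}
For small $s$, the map $x \mapsto x + sc_i\tau(x)$ embeds $\Delta$ in $\bC$ and is conformal near $\partial\Delta$. Its Beltrami coefficient is
$$\frac{sc_i\tau_{\bar x}}{1 + sc_i\tau_x} = sc_i\tau_{\bar x} - s^2c_i^2\tau_x\tau_{\bar x} + O(s^3).$$
Define $\mu_s$ to be this coefficient for $i = 1$ on $\Delta$, the coefficient for $i = 2$ transported by $j$ on $j(\Delta)$, and zero elsewhere. When $j$ is anticonformal, the transport includes complex conjugation.

The embeddings coming from two test functions agree near $\partial\Delta$. They therefore differ by a diffeomorphism of $\Delta$ that is the identity near $\partial\Delta$, and $Z(s) = X^{\mu_s}$ does not depend on $\tau$. For $q \in V$, Stokes' theorem gives
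$$\re\langle\mu', q\rangle = \re\int_\Delta (c_1 + c_2\rho)\,q\,\tau_{\bar x} = \pi\re\big((c_1 + c_2\rho(0))\,q(0)\big) = 0.$$
Moreover,
$$\re\langle\mu'', q\rangle = -\re\int_\Delta hq\,\tau_x\tau_{\bar x}, \qquad \|\mu'\|_q^2 = \int_\Delta (|c_1|^2 + |c_2|^2|\rho|)\,|q|\,|\tau_{\bar x}|^2.$$
The lemma now follows from Proposition \ref{Beta}.
\end{proof}

\subsubsection{A Multiple Zero Near the Center}

\begin{lemma}\label{Evaluate}
Suppose $q \in V$ vanishes to order at least two at $x = a$, where $|a| < 1/8$, and let $F = hq$. Then
$$\left|\beta(q) - \re\left(\frac{\pi}{4}F''(a) - \frac{\pi}{6}\,aF'''(0)\right)\right| \leq B'\,(1 + C(q))\,\|q\|\,|a|^2,$$
where $B'$ is independent of $q$ and $a$.
\end{lemma}

\begin{proof}
Let $\chi(t)$ be a smooth real function that vanishes near $0$ and equals $1$ for $t \geq 1/4$. By using logarithmic cutoffs, its energy $\cE = \int t\chi'(t)^2\,dt$ can be made arbitrarily small. Fix a smooth function $\eta$ on $\Delta$ that vanishes for $|x| \leq 1/2$ and equals $1$ for $|x| \geq 3/4$. We use the test function
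$$\tau(x) = \frac{\chi(|x - a|)}{x - a} + \eta(x)\left(\frac{1}{x} - \frac{1}{x - a}\right).$$
Its derivative $\tau_{\bar x}$ is supported in the disjoint sets $U_1 = \{|x - a| \leq 1/4\}$ and $U_2 = \{1/2 \leq |x| \leq 3/4\}$.

On $U_1$, with $t = |x - a|$,
$$\tau_{\bar x} = \frac{\chi'(t)}{2t}, \qquad \tau_x = \frac{t\chi'(t)/2 - \chi(t)}{(x - a)^2}.$$
The holomorphic function $F/(x - a)^2$ has mean $F''(a)/2$ on circles about $a$. Hence
$$\int_{U_1} F\tau_x\tau_{\bar x} = \frac{\pi}{2}F''(a)\int_0^{1/4}\left(\frac{t\chi'^2}{2} - \chi\chi'\right)dt = \frac{\pi}{4}F''(a)(\cE - 1).$$
Since $|q| = O(t^2)$, we also have $\int_{U_1}|q||\tau_{\bar x}|^2 = O(\cE)$.

On $U_2$ we have $\tau_{\bar x} = -a\eta_{\bar x}/x^2 + O(|a|^2)$ and $\tau_x = -1/x^2 + O(|a|)$. By Stokes' theorem,
$$\int_{U_2} F\tau_x\tau_{\bar x} = a\int_{U_2}\frac{F}{x^4}\,\eta_{\bar x} + O(\|q\||a|^2) = \frac{\pi}{6}\,aF'''(0) + O(\|q\||a|^2),$$
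and $\int_{U_2}|q||\tau_{\bar x}|^2 = O(\|q\||a|^2)$. Substitute into Lemma \ref{Schiffer} and let $\cE \to 0$.
\end{proof}

\subsubsection{Proof of the Proposition}

\begin{proof}[Proof of Proposition \ref{MinusOne}]
Suppose that $\rho$ is not identically $-1$. Shrink the domain of $j$ to a disc in $\Omega$ whose image avoids $\Sigma$, and on which $\rho$ is holomorphic and omits the values $0$ and $-1$. By Lemma \ref{Jets}, the elements of $V$ vanishing to order at least three at a point $a$ form a real analytic vector bundle over this disc. After shrinking again, it has a real analytic section $a \mapsto q_a$ such that $q_a$ has a zero of order exactly three at $a$.

For some constant $C_0$, the set $\{a : C(q_a) \leq C_0\}$ is uncountable, so it has an accumulation point in the disc. Center $\Delta$ at this point. There is then a sequence of nonzero $a_i \to 0$ with $C(q_{a_i}) \leq C_0$ such that $a_i/|a_i|$ converges to some $\zeta$. Write $q_0(x) = bx^3 + O(x^4)$, where $b \neq 0$. Since $h(0) = c^2\rho(0)(1 + \rho(0))$, we may choose $c$ so that
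$$\zeta\,b\,h(0) = 1.$$
Consider the derivative
$$\dot q = \lim_{i \to \infty}\frac{q_{a_i} - q_0}{|a_i|} \in V.$$
We compute $\beta(\dot q)$ in two ways.

The function $F_a = hq_a$ satisfies $F_a''(a) = 0$, and $F_a'''(0) \to 6bh(0)$ as $a \to 0$. Lemma \ref{Evaluate} gives $\beta(q_0) = 0$ and $\beta(q_{a_i}) = -\pi|a_i| + o(|a_i|)$. Since $\beta$ is linear,
$$\beta(\dot q) = -\pi.$$

On the other hand, $q_a(x) = (x - a)^3G(a, x)$, where $G$ is real analytic in $a$ and holomorphic in $x$, and $G(0,0) = b$. Hence $\dot q(x) = -3\zeta bx^2 + O(x^3)$. Thus $\dot q$ has a double zero at $0$, and $(h\dot q)''(0) = -6$. Lemma \ref{Evaluate} with $a = 0$ gives
$$\beta(\dot q) = -\frac{3\pi}{2}.$$
The two values differ, so $\rho$ is identically $-1$.
\end{proof}

\end{document}
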